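\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage{natbib}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\unc}{\operatorname{unc}}

\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{assum}{Assumption}

\title{A Square-Root Law for Unconditional Subspaces\\of Finite-Dimensional Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an arbitrary real normed space of dimension $n$ and any $k\le n$, we find a $k$-dimensional subspace with a basis whose unconditional constant is at most $C\log^2(2k)+C\log^3(2k)\,k/\sqrt n$, where $C$ is an absolute constant. By an example of Figiel and Johnson, this is optimal up to logarithmic factors for every $k$. In particular, every such space contains a sequence of length $\sqrt n$ with polylogarithmic unconditional constant, whereas the Alon--Milman dichotomy gives length $n^{o(1)}$. For $k\le n^{1/2-\varepsilon}$ the bound improves to $C_\varepsilon\log(2k)$. We also show that a logarithmic loss is unavoidable, by constructing spaces in which every sequence of length $n^{0.499}$ has unconditional constant at least $c\log n/\log\log n$.
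\end{abstract}

\section{Introduction}

Ever since \citet{Dvo} showed that normed spaces of large dimension have almost Euclidean subspaces, the local theory of Banach spaces has asked how large a well-structured subspace can be found inside an arbitrary $n$-dimensional space. Euclidean structure is guaranteed only in dimension of order $\log n$ \citep{Mil}, so it is natural to ask for less, and one of the basic weaker requirements is an unconditional basis. The books of \citet{MS} and \citet{TJ} give the background.

Suppose that $y_1,\dots,y_k$ are linearly independent vectors of a real normed space. Their \emph{unconditional constant} $\unc(y_1,\dots,y_k)$ is the least $K$ such that
\[
\Big\|\sum_{i=1}^k\epsilon_ia_iy_i\Big\|\le K\Big\|\sum_{i=1}^ka_iy_i\Big\|\quad\text{for all }a\in\R^k,\ \epsilon\in\{-1,1\}^k.
\]
The best constant that can be guaranteed for $k$ vectors in dimension $n$ is
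\[
u(n,k)=\sup_{\dim E=n}\ \inf_{y_1,\dots,y_k\in E}\unc(y_1,\dots,y_k),\qquad 1\le k\le n.
\]
The theorem of \citet{John} gives $u(n,k)\le\sqrt k$. In the other direction, \citet{FJ} found spaces showing that $u(n,k)\ge ck/\sqrt n$. Thus nothing much longer than $\sqrt n$ can be nearly unconditional in general.

The known positive results are far from this barrier. \citet{AmM} obtained almost unconditional and almost symmetric sequences of polynomial length under additional hypotheses, such as polynomial growth of the averages $\E\|\sum\pm x_i\|$; see also \citet{Gow}. For a general space, \citet{AlM} proved that there is a subspace of dimension $k\ge\exp(c\sqrt{\log n})$ that is $2$-isomorphic to $\ell_2^k$ or to $\ell_\infty^k$. The space $\ell_p^n$ with $p=\sqrt{\log n}$ shows that this dichotomy cannot reach a power of $n$, even with polylogarithmic distortion. More recently, \citet{KN} studied constants very close to one, in subspaces of logarithmic dimension. In infinite dimensions there may be no unconditional basic sequence at all \citep{GM}.

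In this paper we determine $u(n,k)$ up to logarithmic factors in the entire range $1\le k\le n$. Our main result is
\begin{equation}\label{E:main}
c\max\Big(1,\frac{k}{\sqrt n}\Big)\le u(n,k)\le C\log^2(2k)+C\log^3(2k)\,\frac{k}{\sqrt n},
\end{equation}
so the Figiel--Johnson spaces are extremal up to such factors. The upper bound comes from a statement about subsequences. If a norm on $\R^m$ lies between the $\ell_\infty$ norm and a multiple of the $\ell_2$ norm, then on a random set of $\sqrt m$ coordinates all coordinate projections have polylogarithmic operator norm simultaneously. We use random selection together with entropy estimates, as in \citet{BT} and \citet{Bou}. The aim of finding functionals that norm a given set of coordinates and are small elsewhere is familiar from the Ramsey arguments for partial unconditionality; see \citet{Elt} and \citet{DOSZ}. Here the functionals are allowed to be large on an exceptional set. The point is that this set is slightly smaller than the given one, which permits an iteration.

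We give two applications. The first is \eqref{E:main}, along with the bound $u(n,k)\le C_\varepsilon\log(2k)$ for $k\le n^{1/2-\varepsilon}$. In the second we pair this bound with a new example and obtain
\[
c\,\frac{\log n}{\log\log n}\le u(n,k)\le C_\varepsilon\log n\qquad\text{for }n^{0.499}\le k\le n^{1/2-\varepsilon}.
\]
The example adapts the coding method of \citet{MR} and \citet{GM}. Renormings of $c_0$ with a related purpose, for subsequences of an infinite basis, appear in \citet{DOSZ} and in the recent preprint \citep{Near}. Our example has to rule out arbitrary sequences of a given finite length.

Section \ref{S:bound} proves the bound for subsequences. Section \ref{S:app} treats the two applications, and Section \ref{S:concl} lists what is left undetermined. Three technical proofs are placed in the appendix.

The letters $c$ and $C$ stand for positive absolute constants whose values can change from line to line, and $C_\varepsilon$ depends only on $\varepsilon$. Logarithms are natural, and $[m]=\{1,\dots,m\}$.

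\section{Uniform bound on coordinate projections}\label{S:bound}

\subsection{Selection and net bounds}

We need a tail bound for a single functional and a finite family of functionals to apply it to.

Fix integers $1\le k\le m$. Let $\sigma\subset[m]$ be the random set that contains each index independently with probability $k/m$. The following estimate is of the type introduced by \citet{Ben}.

\begin{lem}\label{L:tail}
Let $h\in\R^m$ satisfy $\|h\|_2\le M$, where $M>0$. Let $I\subset[m]$, $1\le j\le k$, $L\ge1$ and $0<\gamma<1$. Put
\[
\Lambda=\log(L^2k),\qquad t=\frac{LMk}{j\sqrt m},\qquad Z=\sum_{i\in\sigma\setminus I}\min\Big(\frac{|h_i|}{t},1\Big).
\]
Then
\[
\Prb\big(Z>(1-\gamma)j\big)\le\Big(\frac{j}{L^2k}\,e^{1+\gamma\Lambda+\Lambda/L}\Big)^j.
\]
\end{lem}
\begin{proof}
See Appendix \ref{A:tail}.
\end{proof}

Now let $\|\cdot\|$ be a norm on $\R^m$, with dual norm $\|\cdot\|_*$ and standard basis $(e_i)$. For $I\subset[m]$, write $\R^I$ for the span of $(e_i)_{i\in I}$ and $a_I$ for the coordinate projection of $a\in\R^m$ onto $\R^I$.

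Let $0<\delta<1$ and let $I$ be nonempty. By the standard volume estimate, the unit sphere of $(\R^I,\|\cdot\|)$ has a $\delta$-net with at most $(3/\delta)^{|I|}$ points. Choose for each of these points a norming functional on $\R^m$. This gives a set $\Hc_I$ in the dual unit ball with
\begin{equation}\label{E:net}
|\Hc_I|\le(3/\delta)^{|I|},\qquad\max_{h\in\Hc_I}\langle h,b\rangle\ge(1-\delta)\|b\|\quad\text{for all }b\in\R^I.
\end{equation}
The sets $\Hc_I$ are fixed once and for all, before $\sigma$ is drawn.

\subsection{The main result}

We work under two assumptions, one on the norm and one on the auxiliary parameters.

\begin{assum}\label{As:norm}
There is $M\ge1$ such that $\|a\|_\infty\le\|a\|\le M\|a\|_2$ for all $a\in\R^m$.
\end{assum}

\begin{assum}\label{As:par}
The numbers $L\ge1$ and $0<\gamma<1$ satisfy
\[
24e^2\,T\,e^{\gamma\Lambda+\Lambda/L}\le L^2,\qquad\text{where }\Lambda=\log(L^2k)\text{ and }T=\lceil\gamma^{-1}\log(2k)\rceil.
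\]
\end{assum}

Assumption \ref{As:norm} implies that $\|h\|_2\le M$ whenever $\|h\|_*\le1$. We shall see in Section \ref{S:sub} that every normed space has a subspace of proportional dimension on which it holds with an absolute constant $M$. Assumption \ref{As:par} is what the union bound below requires, and two ways to satisfy it are given in the remarks. From now on we take $\delta=1/(2T)$ in \eqref{E:net}.

The first lemma says that, on $\sigma\setminus I$, each functional in $\Hc_I$ is small outside a set with fewer elements than $I$.

\begin{lem}\label{L:shrink}
Under Assumptions \ref{As:norm} and \ref{As:par}, the following holds with probability at least $2/3$. For every $I\subset\sigma$ with $1\le|I|\le k$ and every $h\in\Hc_I$, there is $I'\subset\sigma\setminus I$ such that
\begin{equation}\label{E:shrink}
|I'|\le(1-\gamma)|I|\qquad\text{and}\qquad\sum_{i\in\sigma\setminus(I\cup I')}|h_i|\le\frac{LMk}{\sqrt m}.
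\end{equation}
\end{lem}
\begin{proof}
Fix $I\subset[m]$ with $|I|=j\in[k]$ and fix $h\in\Hc_I$. Let $t$ and $Z$ be as in Lemma \ref{L:tail}, and set $I'=\{i\in\sigma\setminus I:|h_i|>t\}$. Then $|I'|\le Z$, and the sum in \eqref{E:shrink} is at most $tZ$. So \eqref{E:shrink} holds as soon as $Z\le(1-\gamma)j$.

The variable $Z$ depends only on $\sigma\setminus I$, and is therefore independent of the event $\{I\subset\sigma\}$, which has probability $(k/m)^j$. Recall that $\binom mj(k/m)^j\le(ek/j)^j$ and $|\Hc_I|\le(6T)^j$. By Lemma \ref{L:tail}, the probability that the assertion fails is at most
\[
\sum_{j=1}^k\Big(\frac{ek}{j}\cdot6T\cdot\frac{j}{L^2k}\,e^{1+\gamma\Lambda+\Lambda/L}\Big)^j=\sum_{j=1}^k\Big(\frac{6e^2T\,e^{\gamma\Lambda+\Lambda/L}}{L^2}\Big)^j\le\sum_{j\ge1}4^{-j}=\frac13.\qedhere
\]
\end{proof}

The second lemma is deterministic. It converts this shrinking into a bound on all coordinate projections.

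\begin{lem}\label{L:iterate}
Suppose that $\sigma$ has the property described in Lemma \ref{L:shrink}, and let $\tau\subset\sigma$ have $k$ elements. Then
\[
\|a_I\|\le2T\Big(1+\frac{LMk}{\sqrt m}\Big)\|a\|\qquad\text{for all }a\in\R^\tau\text{ and }I\subset\tau.
\]
\end{lem}
\begin{proof}
Assume that $\|a\|=1$, so that $|a_i|\le1$ for all $i$. Put $\beta=1+LMk/\sqrt m$ and
\[
F(j)=\max\{\|a_I\|:I\subset\tau,\ |I|\le j\},\qquad 0\le j\le k.
\]
Let $I\subset\tau$ be nonempty. Choose $h\in\Hc_I$ with $\langle h,a_I\rangle\ge(1-\delta)\|a_I\|$, and let $I'$ be as in \eqref{E:shrink}. Then
\[
(1-\delta)\|a_I\|\le\langle h,a\rangle-\langle h,a_{I'\cap\tau}\rangle-\sum_{i\in\tau\setminus(I\cup I')}h_ia_i\le\beta+\|a_{I'\cap\tau}\|.
\]
Since $F$ is nondecreasing, it follows that
\[
F(j)\le\frac{\beta+F(\lfloor(1-\gamma)j\rfloor)}{1-\delta}.
\]
We have $(1-\gamma)^Tk\le e^{-\gamma T}k<1$ and $F(0)=0$. Applying the last inequality at most $T$ times gives $F(k)\le T\beta(1-\delta)^{-T}$. Finally, $(1-\delta)^T\ge1-T\delta=1/2$.
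\end{proof}

The size of $\sigma$ is binomial with integer mean $k$, so its median is also $k$ \citep{KB}. Thus $|\sigma|\ge k$ with probability at least $1/2$, and with probability at least $1/6$ both this event and that of Lemma \ref{L:shrink} occur. A change of signs replaces $a\in\R^\tau$ by $a_I-a_{\tau\setminus I}$ for some $I\subset\tau$. Lemma \ref{L:iterate} now gives the result of this section.

\begin{theorem}\label{T:subseq}
Let $1\le k\le m$. Under Assumptions \ref{As:norm} and \ref{As:par}, there is $\tau\subset[m]$ with $|\tau|=k$ and
\[
\unc\big((e_i)_{i\in\tau}\big)\le4T\Big(1+\frac{LMk}{\sqrt m}\Big).
\]
\end{theorem}

\noindent{\bf Remarks}
\begin{itemize}
\item[(i)] Write $\ell=\log(2k)$ and take $L=200\ell$ and $\gamma=1/\Lambda$. Then $1<\Lambda\le3\ell+2\log200\le19\ell\le L$ and $T\le19\ell^2+1\le22\ell^2$. Since $24e^4\cdot22<200^2$, Assumption \ref{As:par} holds. Hence one can always achieve
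\begin{equation}\label{E:choice1}
\unc\big((e_i)_{i\in\tau}\big)\le C\log^2(2k)+C\log^3(2k)\,\frac{Mk}{\sqrt m}.
\end{equation}

\item[(ii)] Let $0<\varepsilon<1/2$, $m\ge n/2$ and $k\le n^{1/2-\varepsilon}$. Take $L=n^\varepsilon$ and $\gamma=\varepsilon$. Then $\Lambda\le\log n$, $e^{\gamma\Lambda}\le L$ and $T\le2\varepsilon^{-1}\log(2k)$. For $n\ge n_0(\varepsilon)$ we also have $k\le m$, $\Lambda\le L$ and $24e^3T\le L$, so Assumption \ref{As:par} holds. As $Lk/\sqrt m\le\sqrt2$, we obtain
\begin{equation}\label{E:choice2}
\unc\big((e_i)_{i\in\tau}\big)\le CM\varepsilon^{-1}\log(2k).
\end{equation}

\item[(iii)] The argument has no room to spare in the exponent. In the proof of Lemma \ref{L:shrink}, the factor $(k/j)^j$ that counts the subsets of $\sigma$ is cancelled exactly by the factor $(j/k)^j$ that the $\ell_2$ bound on $h$ supplies.
\end{itemize}

\section{Applications}\label{S:app}

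\subsection{Unconditional subspaces of an arbitrary normed space}\label{S:sub}

We use three classical results.
\begin{itemize}
\item \citet{BS}. There is an absolute constant $M$ such that every $n$-dimensional normed space contains vectors $x_1,\dots,x_m$, $m\ge n/2$, with $\|a\|_\infty\le\|\sum_ia_ix_i\|\le M\|a\|_2$ for all $a\in\R^m$.
\item \citet{Kas}. There is an absolute constant $c_0>0$ such that, for every $n$ and $N=2n$, some $n$-dimensional subspace $E_n\subset\R^N$ satisfies
\begin{equation}\label{E:kashin}
\|x\|_1\ge c_0\sqrt N\,\|x\|_2\qquad\text{for all }x\in E_n.
\end{equation}
\item \citet{Vaa}. Every section of $[-1,1]^N$ by a $k$-dimensional linear subspace has $k$-dimensional volume at least $2^k$.
\end{itemize}

Let $E$ be any $n$-dimensional normed space. For the Bourgain--Szarek vectors, the norm $a\mapsto\|\sum_ia_ix_i\|$ satisfies Assumption \ref{As:norm}. If $k\le m$, the bounds \eqref{E:choice1} and \eqref{E:choice2} therefore apply to a subsequence of $(x_i)$, and $k/\sqrt m\le\sqrt2\,k/\sqrt n$. The finitely many $n<n_0(\varepsilon)$ excluded in \eqref{E:choice2} affect only the constant. If $k>m$, John's theorem gives $u(n,k)\le\sqrt k\le\sqrt2\,k/\sqrt n$.

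The matching lower bound is due to \citet{FJ}, and we include a short proof. Equip $E_n$ with the $\ell_\infty$ norm. Let $y_1,\dots,y_k\in E_n$ have unconditional constant $K$ and span $Y$, and normalize them so that $\|y_i\|_2=1$. For $x=\sum_ia_iy_i$ and each coordinate $\omega\in[N]$, a suitable choice of signs gives $\sum_i|a_i|\,|y_i(\omega)|\le K\|x\|_\infty$. Averaging over $\omega$ and using \eqref{E:kashin}, we get $\|a\|_1\le c_0^{-1}K\sqrt N\,\|x\|_\infty$. Thus
\[
Y\cap[-1,1]^N\subset c_0^{-1}K\sqrt N\,\operatorname{conv}(\pm y_1,\dots,\pm y_k).
\]
By Hadamard's inequality, this convex hull has volume at most $2^k/k!$. Vaaler's theorem then yields $K\ge c_0(k!)^{1/k}/\sqrt N\ge c_0k/(e\sqrt N)$. We have proved the following.

\begin{theorem}\label{T:sub}
For all $1\le k\le n$,
\[
c\max\Big(1,\frac k{\sqrt n}\Big)\le u(n,k)\le C\log^2(2k)+C\log^3(2k)\,\frac k{\sqrt n}.
\]
If $k\le n^{1/2-\varepsilon}$ for some $0<\varepsilon<1/2$, then $u(n,k)\le C_\varepsilon\log(2k)$.
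\end{theorem}

\noindent{\bf Remarks}
\begin{itemize}
\item[(i)] For $C\log^2(2n)\le K\le\sqrt n$, every $n$-dimensional space contains a $K$-unconditional sequence of length $\lfloor cK\sqrt n/\log^3(2n)\rfloor$. Some spaces contain none of length greater than $CK\sqrt n$.
\item[(ii)] A basis and its dual basis have the same unconditional constant. Applying the theorem to $E^*$ shows that it also holds with quotients in place of subspaces. So every centrally symmetric convex body in $\R^n$ has a section, and also a projection, of dimension $\lfloor\sqrt n\rfloor$ within Banach--Mazur distance $C\log^3(2n)$ of a body that is invariant under all coordinate reflections.
\end{itemize}

\subsection{Order of the constant below the threshold}\label{S:example}

We now show that the logarithm in the second part of Theorem \ref{T:sub} is needed, up to a factor $\log\log n$. We renorm $E_n$ by functionals that are sums of averages over sets $I_1,\dots,I_T$ of increasing size. Each set is confined to a sparse random region determined by its predecessors.

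Throughout this subsection, $N=2n$ is larger than a suitable absolute constant. The letter $T$ is reassigned, and we set
\[
p=N^{-0.1},\qquad\theta=N^{-0.05},\qquad D=\lfloor N^{0.01}\rfloor,\qquad q=\lfloor N^{0.49}\rfloor,
\]
\[
R=\lceil4\log^3N\rceil,\qquad T=\Big\lfloor\frac{0.01\log N}{\log R}\Big\rfloor,\qquad j_t=\lfloor N^{0.02}\rfloor R^t\quad(0\le t\le T).
\]
Note that $j_T\le N^{0.03}$ and $c\log N/\log\log N\le T\le0.01\log N$.

A \emph{word} of length $|z|=t$, where $0\le t\le T$, is a sequence $z=(\nu,I_1,\dots,I_t)$ with $\nu\in[N]$, $I_s\subset[N]$ and $|I_s|=j_s$. Its truncation to length $s\le t$ is denoted by $z|_s$. Since $1+j_1+\dots+j_t\le2j_t$, there are at most $N^{2j_t}$ words of length $t$. Let $\Zc$ be the set of words of length less than $T$.

A \emph{system} is a family of disjoint sets $B_1,\dots,B_q\subset[N]$, each of size at most $D$, together with points $\omega_i\in B_i$. Given a system and sets $\Gamma(z)\subset[N]$ for $z\in\Zc$, write
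\[
G(z)=\{i:\omega_i\in\Gamma(z)\},\qquad H(z)=\{i:B_i\cap\Gamma(z)\neq\emptyset\}.
\]

\begin{lem}\label{L:regions}
The sets $\Gamma(z)$ can be chosen so that, for every system, there are $\Zc_1,\Zc_2\subset\Zc$ with $|\Zc_1|\le N^{0.19}$, $|\Zc_2|\le N$ and the following properties:
\begin{itemize}
\item[(a)] $|G(z)|\ge pq/2$ for all $z\in\Zc\setminus\Zc_1$;
\item[(b)] $|G(z)\cap H(z')|\le\theta pq$ for all distinct $z,z'\in\Zc\setminus\Zc_1$;
\item[(c)] $\sum_{i=1}^q\big(|B_i\cap\Gamma(z)|-5\big)_+\le3j_{|z|}\log N$ for all $z\in\Zc\setminus\Zc_2$.
\end{itemize}
\end{lem}
\begin{proof}
See Appendix \ref{A:regions}.
\end{proof}

Fix such sets. Call a word $z=(\nu,I_1,\dots,I_T)$ \emph{special} if $I_t\subset\Gamma(z|_{t-1})$ for $t=1,\dots,T$. For $x\in\R^N$ define
\[
\phi_z(x)=\sum_{t=1}^T\frac1{j_t}\sum_{\omega\in I_t}x(\omega),\qquad\|x\|=\max\Big(\|x\|_\infty,\ \max_{z\text{ special}}|\phi_z(x)|\Big).
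\]
This is a norm with
\begin{equation}\label{E:equiv}
\|x\|_\infty\le\|x\|\le T\|x\|_\infty.
\end{equation}
Our example is the subspace $E_n$ of \eqref{E:kashin} with this norm. The next lemma reduces an arbitrary sequence in it to one with small disjoint supports.

\begin{lem}\label{L:disjoint}
Let $y_1,\dots,y_k\in E_n$, where $k\ge n^{0.499}$, have unconditional constant at most $T$ for the norm $\|\cdot\|$. After multiplying the vectors by nonzero scalars and passing to a subsequence of length $q$, there is a system $(B_i,\omega_i)_{i\le q}$ and a decomposition $y_i=b_i+r_i$ in $\R^N$ such that $b_i$ is supported on $B_i$,
\[
\|b_i\|_\infty=b_i(\omega_i)=1,\qquad\text{and}\qquad\Big\|\sum_{i=1}^q\epsilon_ir_i\Big\|\le1\quad\text{for all }\epsilon\in\{-1,0,1\}^q.
\]
\end{lem}
\begin{proof}
See Appendix \ref{A:disjoint}.
\end{proof}

Let $y_1,\dots,y_k\in E_n$, $k\ge n^{0.499}$, have unconditional constant $K$. We claim that $K\ge(T-1)/4$. We may assume that $K\le T$. Apply Lemma \ref{L:disjoint}, and let $\Zc_1,\Zc_2$ correspond to the resulting system.

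Choose $\nu\in[N]$ that is not the first entry of any word in $\Zc_1$, and put $z_0=(\nu)$. Call an index $i\in[q]$ \emph{forbidden} if $B_i$ meets one of the sets that occur in a word of $\Zc_1$. The sets $B_i$ are disjoint, so there are at most $2j_T|\Zc_1|\le2N^{0.22}$ forbidden indices.

We construct disjoint sets $A_1,\dots,A_T\subset[q]$ with $|A_t|=j_t$ that contain no forbidden index. Writing $I_t=\{\omega_i:i\in A_t\}$ and $z_t=(\nu,I_1,\dots,I_t)$, we require that $A_t\subset G(z_{t-1})$ and
\begin{equation}\label{E:sparse}
\sum_{i\in A_t}|B_i\cap\Gamma(z)|\le4j_{|z|}\log N\qquad\text{for all }z\in\Zc\setminus\Zc_1\text{ with }z\ne z_{t-1}.
\end{equation}
Suppose that $z_{t-1}$ has been constructed. It is not in $\Zc_1$, by the choice of $\nu$. Remove from $G(z_{t-1})$ the forbidden indices and the at most $2j_T$ indices already used. By (a), the remaining set $G'$ has at least $pq/4$ elements. Let $A_t$ be a uniformly random subset of $G'$ of size $j_t$. For $z$ as in \eqref{E:sparse}, property (b) gives $|G'\cap H(z)|\le4\theta|G'|$. Hence, for every integer $v\ge1$,
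\[
\Prb\big(|A_t\cap H(z)|\ge v\big)\le\binom{j_t}{v}(4\theta)^v\le N^{-0.01v}.
\]
Use this with $v=300j_{|z|}$ for all such $z$, and with $v=200$ for those that lie in $\Zc_2$. The probabilities add up to at most $\sum_{s<T}N^{-j_s}+N^{-1}<1$, so we can fix $A_t$ for which none of these events occurs. If $z\notin\Zc_2$, then by (c) the sum in \eqref{E:sparse} is at most $5\cdot300j_{|z|}+3j_{|z|}\log N$. If $z\in\Zc_2$, it is at most $200D\le j_0$. In both cases \eqref{E:sparse} follows.

Now consider the vectors
\[
x^+=\sum_{t=1}^T\sum_{i\in A_t}b_i,\qquad x^-=\sum_{t=1}^T(-1)^t\sum_{i\in A_t}b_i.
\]
The word $z_T$ is special and $\phi_{z_T}(x^+)=T$, so $\|x^+\|\ge T$.

On the other hand, $\|x^-\|_\infty=1$. Let $z'=(\nu',I_1',\dots,I_T')$ be any special word. We refer to $j_t^{-1}\sum_{\omega\in I_t'}x^-(\omega)$ as the $t$-th term of $\phi_{z'}(x^-)$. Call $s\in\{0,\dots,T-1\}$ \emph{marked} if $z'|_s\in\Zc_1$ or $z'|_s=z_s$.

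If $s$ is not marked, then $z'|_s$ lies outside $\Zc_1$ and differs from all of $z_0,\dots,z_{T-1}$. Summing \eqref{E:sparse} over $t$ shows that $\Gamma(z'|_s)$ contains at most $4Tj_s\log N$ points of the support of $x^-$. Since $I'_{s+1}\subset\Gamma(z'|_s)$, the $(s+1)$-th term has modulus at most
\[
\frac{4Tj_s\log N}{j_{s+1}}=\frac{4T\log N}{R}\le\frac1T.
\]
If no $s$ is marked, this gives $|\phi_{z'}(x^-)|\le1$. Otherwise, let $s$ be the largest marked index and split the terms into three groups.
\begin{itemize}
\item The terms with $t>s+1$ contribute at most $1$ in total, by the last estimate.
\item The term with $t=s+1$ has modulus at most $\|x^-\|_\infty=1$.
\item If $z'|_s\in\Zc_1$, the terms with $t\le s$ vanish, because no forbidden index was used. If $z'|_s=z_s$, they are equal to $(-1)^t$, and their sum has modulus at most $1$.
\end{itemize}
Therefore $\|x^-\|\le3$.

Replacing each $b_i$ by $y_i$ changes the norms of $x^+$ and $x^-$ by at most $1$. The two resulting vectors differ only in the signs of their coefficients, so $T-1\le4K$, as claimed. Bounded values of $n$ are covered by $u(n,k)\ge1$, and we arrive at the following result.

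\begin{theorem}\label{T:lower}
For $n\ge3$ and $n^{0.499}\le k\le n$,
\[
u(n,k)\ge c\,\frac{\log n}{\log\log n}.
\]
\end{theorem}

\noindent{\bf Remarks}
\begin{itemize}
\item[(i)] Theorems \ref{T:sub} and \ref{T:lower} together give $u(n,\lceil n^\alpha\rceil)=(\log n)^{1+o(1)}$ for each fixed $\alpha$ with $0.499\le\alpha<1/2$.
\item[(ii)] For a fixed constant $K$ and large $n$, there are $n$-dimensional spaces with no $K$-unconditional sequence of length $\lceil n^{0.499}\rceil$. So the Figiel--Johnson exponent $1/2$ is attained when $K$ may grow logarithmically, and is not attained when $K$ is bounded. We made no attempt to optimize the number $0.499$.
\end{itemize}

\section{Conclusion}\label{S:concl}

We have shown that the best unconditional constant guaranteed for a $k$-dimensional subspace of an $n$-dimensional normed space is $\max(1,k/\sqrt n)$ up to logarithmic factors, for all $k$. Just below the threshold $k=\sqrt n$, the constant is logarithmic up to a factor $\log\log n$. Our bounds do not identify the exact power of the logarithm at and above the threshold. They also do not determine the optimal length for a bounded unconditional constant, where we prove only the upper bound $n^{0.499}$.

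\appendix

\section{Proof of Lemma \ref{L:tail}}\label{A:tail}

Put $v_i=\min(|h_i|/t,1)$. By the Cauchy--Schwarz inequality and the definition of $t$,
\[
\frac km\sum_{i=1}^mv_i\le\frac km\cdot\frac{M\sqrt m}{t}=\frac jL,\qquad\frac km\sum_{i=1}^mv_i^2\le\frac km\cdot\frac{M^2}{t^2}=\frac{j^2}{L^2k}.
\]
Let $\lambda=\log(L^2k/j)$, so that $0\le\lambda\le\Lambda$. Comparing power series gives $e^{\lambda v}-1\le\lambda v+e^\lambda v^2$ for $0\le v\le1$. Hence
\[
\E e^{\lambda Z}=\prod_{i\notin I}\Big(1+\frac km\big(e^{\lambda v_i}-1\big)\Big)\le\exp\Big(\frac{\lambda j}{L}+e^\lambda\frac{j^2}{L^2k}\Big)=\exp\Big(\frac{\lambda j}L+j\Big).
\]
By Markov's inequality,
\[
\Prb\big(Z>(1-\gamma)j\big)\le e^{-\lambda j}\exp\Big(j\Big(1+\gamma\lambda+\frac\lambda L\Big)\Big).
\]
It remains to use $e^{-\lambda}=j/(L^2k)$ and $\lambda\le\Lambda$. $\blacksquare$

\section{Proof of Lemma \ref{L:regions}}\label{A:regions}

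Include each $\omega\in[N]$ in $\Gamma(z)$ with probability $p$, independently for all pairs $(\omega,z)$. We have $|\Zc|\le TN^{2j_T}\le\exp(N^{0.04})$. A system can be described by listing each $B_i$ as a sequence of length $D$ that starts with $\omega_i$, with repetitions allowed. So there are at most $N^{Dq}\le\exp(N^{0.5}\log N)$ systems. Fix one of them.

Call a single word an \emph{obstruction} if it violates the inequality in (a). Call an ordered pair of distinct words an obstruction if it violates the inequality in (b).

The variable $|G(z)|$ is binomial with mean $pq$, so Chernoff's bound shows that a given word is an obstruction with probability at most $e^{-pq/8}$. Since the sets $B_i$ are disjoint, for $z\ne z'$ the variable $|G(z)\cap H(z')|$ is a sum of independent indicators. Its mean is at most $p^2Dq\le e^{-2}\theta pq$, so a given pair is an obstruction with probability at most $e^{-\theta pq}$. The expected number of obstructions is therefore at most
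\[
|\Zc|\,e^{-pq/8}+|\Zc|^2e^{-\theta pq}\le\exp(-N^{0.33}).
\]
Events of this kind that involve pairwise disjoint sets of words are independent. The probability that there are $\lceil N^{0.18}\rceil$ pairwise disjoint obstructions is thus at most
\[
\exp(-N^{0.33})^{\lceil N^{0.18}\rceil}\le\exp(-N^{0.51}).
\]
If there are not that many, let $\Zc_1$ consist of the words in a maximal family of pairwise disjoint obstructions. Then $|\Zc_1|\le N^{0.19}$. Every obstruction contains a word of $\Zc_1$, so (a) and (b) hold.

For (c), fix $z$ and let $Y_i=|B_i\cap\Gamma(z)|$. These variables are independent and satisfy $\Prb(Y_i=l)\le(pD)^l$. Hence
\[
\E e^{(Y_i-5)_+}\le1+\sum_{l\ge6}(epD)^l\le1+2e^6N^{-0.54}\le1+\frac1q.
\]
By Markov's inequality, $z$ violates the inequality in (c) with probability at most $eN^{-3j_{|z|}}$. Let $\Zc_2$ be the set of words that do. Then
\[
\E|\Zc_2|\le e\sum_{s<T}N^{-j_s}\le\frac1e.
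\]
Different words belong to $\Zc_2$ independently, so $\Prb(|\Zc_2|\ge N)\le(\E|\Zc_2|)^N\le e^{-N}$.

Finally, $\exp(N^{0.5}\log N)\big(\exp(-N^{0.51})+e^{-N}\big)<1$. So one choice of the sets $\Gamma(z)$ works for all systems. $\blacksquare$

\section{Proof of Lemma \ref{L:disjoint}}\label{A:disjoint}

Multiplying the vectors by nonzero scalars does not change their unconditional constant. We may therefore assume that $\|y_i\|_\infty=y_i(\omega_i)=1$ for some $\omega_i\in[N]$. Put $S=\max_\omega\sum_i|y_i(\omega)|$, and note that $\sum_iy_i(\omega)^2\le S$ for all $\omega$. Let $(\epsilon_i)$ be independent random signs. Unconditionality, \eqref{E:equiv} and the usual bound for the maximum of $2N$ sub-Gaussian variables give
\[
S\le\max_\epsilon\Big\|\sum_i\epsilon_iy_i\Big\|\le T\,\E\Big\|\sum_i\epsilon_iy_i\Big\|\le T^2\,\E\Big\|\sum_i\epsilon_iy_i\Big\|_\infty\le T^2\sqrt{2S\log(2N)}.
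\]
Thus $S\le2T^4\log(2N)\le\log^5N$.

By \eqref{E:kashin},
\[
\sum_i\|y_i\|_2\le\frac{\sum_i\|y_i\|_1}{c_0\sqrt N}\le\frac{S\sqrt N}{c_0}.
\]
Since $k\ge N^{0.499}/2$, at least $k/2$ of the vectors satisfy $\|y_i\|_2\le N^{0.002}$, and we discard the others. Let
\[
\eta=\log^{-3}N,\qquad B_i=\{\omega:|y_i(\omega)|>\eta\}.
\]
Then $\omega_i\in B_i$ and $|B_i|\le N^{0.004}\eta^{-2}\le N^{0.005}\le D$. Each point of $[N]$ belongs to at most $S/\eta\le\log^8N$ of these sets, so each $B_i$ meets at most $N^{0.005}\log^8N$ of them. A greedy selection leaves at least $N^{0.493}$ indices whose sets $B_i$ are pairwise disjoint. For these indices, let $b_i$ be the restriction of $y_i$ to $B_i$, and let $r_i=y_i-b_i$.

Now retain each of these indices independently with probability $\rho=\log^{-7}N$. For fixed $\omega$, let $W(\omega)$ be the sum of $|r_i(\omega)|$ over the retained indices. Its terms lie in $[0,\eta]$, and $e^v-1\le2v$ on $[0,1]$. Therefore
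\[
\E e^{W(\omega)/\eta}\le e^{2\rho S/\eta}\le N^2,\qquad\Prb\big(W(\omega)>4\eta\log N\big)\le N^{-2}.
\]
The expected number of retained indices is at least $N^{0.493}\log^{-7}N\ge2q$, so at least $q$ are retained with probability tending to one. Hence there is an outcome with at least $q$ retained indices and
\[
\max_\omega W(\omega)\le4\eta\log N\le\frac1T.
\]
Keep exactly $q$ of them. For any $\epsilon\in\{-1,0,1\}^q$, inequality \eqref{E:equiv} gives $\|\sum_i\epsilon_ir_i\|\le T\max_\omega W(\omega)\le1$. $\blacksquare$

\end{document}
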